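\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ED}{E^{\mathrm D}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[Charged bosons in a magnetic field]{The ground state energy of charged bosons\\ in a homogeneous magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of the ground state energy of $N$ bosons with charges $\pm1$ in a homogeneous magnetic field, uniformly in the field strength $B$. Dyson's $N^{7/5}$ law holds up to $B\sim N^{2/5}$. It is then replaced by an $N^{9/7}B^{2/7}$ law and, beyond $B\sim N^{4/3}$, by an $N^{5/3}\ln^2(B/N^{4/3})$ law. For each of the three laws we obtain the sharp constant.
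\end{abstract}

\maketitle

\section{Introduction and main results}

Matter made of charged bosons is unstable: its binding energy grows faster than the number of particles. In this paper we ask how fast it grows in a homogeneous magnetic field of strength $B\geq 0$. The Hamiltonian is
$$
H_N=\sum_{i=1}^N h_i+\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|}\,,\qquad h=(-i\nabla+eA)^2-B\,,
$$
where $A(x)=\frac B2(-x_2,x_1,0)$. As in \cite{LiSo}, the charge $e=\pm1$ is treated as a variable. We denote by $E(N,B)$ the bottom of the spectrum of $H_N$ on symmetric functions in $L^2((\R^3\times\{\pm1\})^N)$. Since we have subtracted the energy $B$ of an isolated particle, $-E(N,B)$ is the binding energy.

For $B=0$ the answer is known. Dyson \cite{Dy} proved that $E(N,0)\leq -cN^{7/5}$ and, on the basis of Foldy's calculation \cite{Fo}, conjectured the sharp constant. Conlon, Lieb and Yau \cite{CLY} showed that the exponent $7/5$ is correct. The conjecture was proved by Lieb and Solovej \cite{LiSo} (lower bound) and Solovej \cite{So} (upper bound).

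Strong fields are known to enhance the binding of atoms. This has been analyzed for fermionic electrons in \cite{LiSoYn}, for bosonic ones in \cite{BaSe}, and at fixed particle number in \cite{BaSoYn}. There the binding is produced by a fixed nucleus. In our problem the mean electrostatic energy is non-negative, and all the binding comes from correlations. The diamagnetic inequality gives only $E(N,B)\geq E(N,0)-NB$, and to our knowledge even the order of magnitude of $E(N,B)$ for $B\gg N^{2/5}$ has not been determined. Let
$$
\epsilon=\epsilon(N,B)=
\begin{cases}
N^{2/5} & \text{if } B\leq N^{2/5},\\
(NB)^{2/7} & \text{if } N^{2/5}\leq B\leq N^{4/3},\\
N^{2/3}\left(1+\ln(B/N^{4/3})\right)^2 & \text{if } B\geq N^{4/3}.
\end{cases}
$$
This is the binding energy per particle, in the following sense.

\begin{theorem}\label{order}
There are constants $C$ and $N_0$ such that for all $N\geq N_0$ and all $B\geq 0$,
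$$
-C\,N\epsilon(N,B)\leq E(N,B)\leq -C^{-1}N\epsilon(N,B)\,.
$$
The lower bound holds for all $N\geq1$ and without any symmetry restriction.
\end{theorem}

\bigskip

We next turn to the sharp constants. The magnetic version of Dyson's energy is
$$
\ED(N,B)=\inf\Big\{\int_{\R^3}\Big(|(-i\nabla+A)\phi|^2-B|\phi|^2-J|\phi|^{5/2}\Big)dx:\ \|\phi\|^2=N\Big\},
$$
where $J=2^{5/4}\Gamma(3/4)/(5\pi^{1/4}\Gamma(5/4))$ is Foldy's constant in our units. (It is $2^{-1/4}$ times the constant $I_0$ of \cite{LiSo}, where the kinetic energy is $-\frac12\Delta$.)

\begin{theorem}\label{sharp}
Let $N\to\infty$ and let $B$ depend on $N$.
\begin{enumerate}
\item[(a)] If $B\leq N^{4/3-\eta}$ for some fixed $\eta>0$, then $E(N,B)/\ED(N,B)\to1$.
\item[(b)] If $B/N^{4/3}\to\infty$, then
$$
E(N,B)=-(c_2+o(1))\,N^{5/3}\ln^2\frac{B}{N^{4/3}}\,,\qquad c_2=\frac{12^{1/3}}{20\,\pi^{4/3}}\,.
$$
\end{enumerate}
\end{theorem}

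In the transition region $N^{4/3-o(1)}\leq B\leq CN^{4/3}$, Theorem \ref{order} gives the order of the energy, but we do not identify the constant.

\subsection*{Explicit constants}

By scaling, $\ED(N,B)=N^{7/5}\ED(1,B/N^{2/5})$. Away from $B\sim N^{2/5}$, part (a) of Theorem \ref{sharp} and Lemma \ref{func} below yield

\begin{corollary}\label{explicit}
Let $N\to\infty$. If $B/N^{2/5}\to0$, then $N^{-7/5}E(N,B)\to\ED(1,0)$. If $B/N^{2/5}\to\infty$ and $B\leq N^{4/3-\eta}$, then
$$
E(N,B)=-(c_1+o(1))\,N^{9/7}B^{2/7},\qquad
c_1=\frac{112}9\Big(\frac{35}{64\pi}\Big)^{2/7}\Big(\frac J{20}\Big)^{8/7}.
$$
\end{corollary}

The exponents have a simple interpretation. For $B\gg N^{2/5}$ the particles form a needle of radius $B^{-1/2}$ and some length $L$. Balancing $L^{-2}$ against Foldy's energy $(NB/L)^{1/4}$ gives $(NB)^{2/7}$ per particle. At $B\sim N^{4/3}$ the correlation length reaches the radius of the needle, and the correlations become one-dimensional.

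\subsection*{Method of proof}

In a strong field the zero-point energy $NB$ is much larger than the binding energy, so we cannot afford to lose any fixed fraction of it. In Section \ref{sec:order} we therefore split the Coulomb potential into anisotropic pieces, and reduce each piece to a one-body problem using only the motion along the field. In Section \ref{sec:sharp} we obtain the Bogoliubov energy from an operator inequality related to the uncertainty principle of Pitaevskii and Stringari \cite{PiSt}. It applies to the full interaction, and so no separate estimates of cubic or quartic terms are needed. We take the sliding localization from \cite{CLY}, and the separation of high and low momenta from \cite{LiSo}. The theorems of these papers are not used, and we recover their lower bounds on $E(N,0)$. The trial states in Section \ref{sec:upper} are adapted from \cite{Dy,So}.

\subsection*{Notation}

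We write $x=(x_\perp,x_3)$ and $\hat w(\xi)=\int e^{-i\xi x}w(x)\,dx$. We put
$$
g=1+\ln_+(B/N^{4/3})\,,\qquad k=\epsilon/g\,,\qquad V[w]=\sum_{i<j}e_ie_jw(x_i-x_j)\,.
$$
Note that $h\geq-\partial_3^2$, and that $V[w]\geq-Nw(0)/2$ if $\hat w\geq0$. Inequalities between operators are understood as inequalities between quadratic forms on smooth, compactly supported functions.

\section{Proof of the lower bound in Theorem \ref{order}}\label{sec:order}

\subsection{Decomposition of the Coulomb potential}

We refine the decomposition of Fefferman and de la Llave \cite{FeLl} by Calder\'on's formula in the variable $x_3$. Fix a real, radial $\varphi_1\in C_c^\infty(\{|x|<1\})$ and a real, odd $\varphi_2\in C_c^\infty(-1,1)$ such that
$$
\int_0^\infty|\hat\varphi_1(u)|^2u\,du=4\pi\,,\qquad \int_0^\infty|\hat\varphi_2(u)|^2\,\frac{du}u=1\,,
$$
where we identify $\hat\varphi_1$ with its radial profile. For $r,t>0$ define $w_{r,t}$ by
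$$
\hat w_{r,t}(\xi)=r^2|\hat\varphi_1(r\xi)|^2|\hat\varphi_2(t\xi_3)|^2\,,
$$
and put
$$
s=\max\{r,t\}\,,\qquad \kappa=\min\{1,t/r\}\,,\qquad Z=\{|x_\perp|<r,\ |x_3|<2s\}\,.
$$
Then
\begin{equation}\label{eq:square}
w_{r,t}(x-x')=\frac1s\int_{\R^3}f(x-y)f(x'-y)\,\frac{dy}{|Z|}\,,
\end{equation}
where $f$ is $\sqrt{4\pi}\,r^2s$ times the convolution, in $x_3$, of $r^{-3}\varphi_1(\cdot/r)$ and $t^{-1}\varphi_2(\cdot/t)$. Since $\varphi_2$ has integral zero, we have
$$
f=s\,\partial_3\tilde f\,,\qquad f,\tilde f\in C_c^\infty(Z)\,,\qquad |f|+|\tilde f|\leq C\kappa\,.
$$
In particular $|w_{r,t}|\leq C\kappa^2/s$, and $w_{r,t}(x)=0$ if $|x_\perp|>2r$. With $dm=dr\,dt/(rt)$ this gives $\int|w_{r,t}(x)|\,dm\leq C/|x_\perp|$. Taking Fourier transforms we find that, almost everywhere,
\begin{equation}\label{eq:decomp}
|x|^{-1}=\int w_{r,t}(x)\,dm\,.
\end{equation}

\subsection{An inequality for a single scale}

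\begin{lemma}\label{single}
For all $r,t,\omega>0$,
$$
\omega\sum_ih_i+V[w_{r,t}]\geq-CN\kappa^2\min\Big\{\frac1s\,,\ \frac{Ns^{1/2}}{\omega^{3/2}}\min\Big\{1,\ r^2B+\frac{r^2}{s\omega}\Big\}\Big\}\,.
$$
\end{lemma}

\begin{proof}
We first reduce to a one-body problem. Let $n_y$ be the number of particles in $y+Z$, and let
$$
F_y=\sum_ie_if(x_i-y)\,,\quad F_y^{(i)}=F_y-e_if(x_i-y)\,,\quad M_y=\sum_if(x_i-y)^2\,.
$$
By \eqref{eq:square}, $V[w_{r,t}]=(2s)^{-1}\int(F_y^2-M_y)\,dy/|Z|$. Let $\theta_y\in[0,1]$ be a function of $n_y$, to be chosen, and put
$$
X_i=\frac12\int(1-\theta_y)\,e_i\tilde f(x_i-y)\,F_y^{(i)}\,\frac{dy}{|Z|}\,.
$$
On the support of the integrand, $n_y$ equals one plus the number of the other particles in $y+Z$, so it does not depend on $x_i$. Hence $X_i$ is smooth in $x_i$ and
$$
\sum_i\partial_{3,i}X_i=\frac1{2s}\int(1-\theta_y)(F_y^2-M_y)\,\frac{dy}{|Z|}\,.
$$
Integration by parts gives $\frac\omega2h_i+\partial_{3,i}X_i\geq-2X_i^2/\omega$. Moreover,
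$$
\sum_{i:\,x_i\in y+Z}(F_y^{(i)})^2=(n_y-2)F_y^2+M_y\leq(n_y-1)_+(F_y^2+M_y)\,.
$$
Using the Schwarz inequality in the definition of $X_i$, we see that $\frac\omega2\sum_i h_i+V[w_{r,t}]$ is bounded from below by
$$
\int\Big(\frac{\theta_y}{2s}(F_y^2-M_y)-\frac{C_1}\omega(1-\theta_y)^2(n_y-1)_+(F_y^2+M_y)\Big)\frac{dy}{|Z|}\,.
$$
We choose $\theta_y=\min\{1,2C_1s(n_y-1)_+/\omega\}$. The integrand is then at least $-\theta_yM_y/s$, and therefore
\begin{equation}\label{eq:onebody}
\frac\omega2\sum_ih_i+V[w_{r,t}]\geq-\sum_iW_i\,,\qquad W_i=C_2\kappa^2\min\Big\{\frac1s,\frac{\nu_i}\omega\Big\}\,,
\end{equation}
where $\nu_i=\#\{j\neq i:\ x_i-x_j\in2Z\}$.

It remains to bound $\frac\omega2h-W$ from below, where $W$ is $W_i$ regarded as a function of $x_i$ with the other variables fixed. One bound is $-C_2\kappa^2/s$. For the others we split at a spectral level and use the diagonal of the spectral projection, as in Rumin's method \cite{Ru} and its version for Landau levels in \cite{FrOl}. Let $\lambda=4C_2/(s\omega)$ and $P=\one(h\leq\lambda)$. Then
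$$
W\leq2PWP+2(1-P)W(1-P)\leq2\int W(x)P(x,x)\,dx+\frac\omega2h\,.
$$
Here $\int W\,dx\leq C\kappa^2Nr^2s/\omega$ and
$$
P(x,x)=\frac B{2\pi^2}\sum_{j\geq0}(\lambda-2jB)_+^{1/2}\leq(B+\lambda)\lambda^{1/2}\,.
$$
(The upper bound also holds for $B=0$.) This gives the bound containing $r^2B+r^2/(s\omega)$.

Finally, we may enlarge $W$ to a function of $x_3$ alone by dropping the condition on the transverse variables in $\nu_i$. Its integral over $\R$ is at most $C\kappa^2Ns/\omega$. The same argument for $-\partial_3^2$ in $L^2(\R)$, where $P(x_3,x_3)=\lambda^{1/2}/\pi$, gives the remaining bound.
\end{proof}

\subsection{Summation over scales}

We now distribute the kinetic energy among the scales. Put $b=\max\{1,B/k^2\}$, $\bar r=kr$, $\bar s=ks$ and
\begin{equation}\label{eq:weight}
z=\kappa\min\{1,\sqrt b\,r/s\}\,,\qquad \omega_{r,t}=\frac1{410\,g}\big(z\min\{\bar s,1/\bar s\}\big)^{1/10}\,.
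\end{equation}
Integrating separately over $t\geq r$ and $t<r$, and using $\ln b\leq g$, we obtain
$$
\int\omega_{r,t}\,dm=\frac{20\,(20+\frac12\ln b)}{410\,g}\leq1\,.
$$
In view of \eqref{eq:decomp}, the lower bound in Theorem \ref{order} follows by integrating the next inequality with respect to $dm$.

\begin{proposition}\label{scales}
For all $N\geq1$, $B\geq0$ and $r,t>0$,
$$
V[w_{r,t}]\geq-\omega_{r,t}\Big(\sum_ih_i+CN\epsilon\Big)\,.
$$
\end{proposition}

\begin{proof}
We apply Lemma \ref{single} with $\omega=\omega_{r,t}$ and estimate the second entry of the outer minimum. If $B\leq N^{4/3}$, then $g=b=1$, $N\leq k^{5/2}$ and $NB\leq k^{7/2}$, so this entry is at most
$$
k\,\omega^{-5/2}\,\bar r^2(\bar s^{1/2}+\bar s^{-1/2})\,.
$$
If $B\geq N^{4/3}$, then $N=(k/g)^{3/2}$ and $g\leq k$, so it is at most
$$
k\,(g\omega)^{-5/2}\big(\bar s^{1/2}\min\{1,b\bar r^2\}+\bar r^2\bar s^{-1/2}\big)\,.
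$$
We have $\kappa\bar r\leq z\bar s$ and $\kappa\min\{1,\sqrt b\,\bar r\}\leq z\max\{1,\bar s\}$. In both cases, therefore,
$$
\omega\sum_ih_i+V[w_{r,t}]\geq-CNk\min\big\{\bar s^{-1},\ z^2\bar s^{1/2}\max\{1,\bar s\}^2(g\omega)^{-5/2}\big\}\,.
$$
For $\bar s\leq1$ the minimum is at most $Cz^{7/4}\bar s^{1/4}$. For $\bar s\geq1$ it is at most
$$
C(\bar s^{-1})^{7/8}(z^{7/4}\bar s^{11/4})^{1/8}=Cz^{7/32}\bar s^{-17/32}\,.
$$
Both expressions are bounded by $Cg\omega$, and $kg=\epsilon$.
\end{proof}

\section{Proof of the lower bound in Theorem \ref{sharp}}\label{sec:sharp}

\subsection{The effective functionals}

We treat the two parts of the theorem together. In case (a) we put
$$
d=3\,,\qquad \Pi=-i\nabla+eA\,,\qquad B_d=B\,,\qquad v_d(p)=4\pi/p^2\,.
$$
In case (b) we put
$$
d=1\,,\qquad \Pi=-i\partial_3\,,\qquad B_d=0\,,\qquad v_d(p)=g\,,
$$
and we identify $\R^d$ with the $x_3$-axis. In both cases $h^{(d)}:=\Pi^2-B_d$ satisfies $0\leq h^{(d)}\leq h$. The Bogoliubov function
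$$
G(t,D)=\tfrac12\Big(t+D-\sqrt{t^2+2tD}\Big)
$$
is homogeneous of degree one, increasing in $D$, and at most $D/2$. The corresponding energy density is
$$
\cF(\rho)=\int_{\R^d}G(p^2,\rho v_d(p))\,\frac{dp}{(2\pi)^d}=
\begin{cases}J\rho^{5/4}&\text{if }d=3,\\ \frac{\sqrt2}{3\pi}(g\rho)^{3/2}&\text{if }d=1.\end{cases}
$$
For $a>0$ we define
$$
\cE(a)=\inf\Big\{(\psi,h^{(d)}\psi)-\frac aN\int_{\R^d}\cF(N|\psi|^2)\,dx:\ \|\psi\|_{L^2(\R^d)}=1\Big\}\,.
$$
By complex conjugation this does not depend on $e$. For $d=3$ we have $N\cE(1)=\ED(N,B)$. We also put $\phi_0(x_\perp)=(B/2\pi)^{1/2}e^{-B|x_\perp|^2/4}$.

\begin{lemma}\label{func}
Assume $B\leq N^{4/3}$ if $d=3$, and $B\geq N^{4/3}$ if $d=1$.
\begin{enumerate}
\item[(i)] One has $-C\epsilon\leq\cE(1)\leq-\epsilon/C$, and $\cE(a)\geq\cE(1)-C(a-1)\epsilon$ for $1\leq a\leq2$.
\item[(ii)] If $d=1$, then $\cE(1)=-c_2\epsilon$.
\item[(iii)] If $d=3$ and $B/N^{2/5}\to\infty$, then $\cE(1)=-(c_1+o(1))\epsilon$. The infimum over functions of the form $\phi_0(x_\perp)u(x_3)$ equals $-c_1\epsilon$.
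\end{enumerate}
Moreover, $\ED(1,\cdot)$ is continuous on $[0,\infty)$.
\end{lemma}

\begin{proof}
We use the one-dimensional identities
\begin{align*}
\inf_{\|u\|\leq1}\int_\R\big(|u'|^2-\lambda|u|^3\big)\,dx&=-\frac{3^{5/3}}{20}\lambda^{4/3}\,,\\
\inf_{\|u\|\leq1}\int_\R\big(|u'|^2-\lambda|u|^{5/2}\big)\,dx&=-\frac{112}9\Big(\frac{35}{32}\Big)^{2/7}\Big(\frac\lambda{16}\Big)^{8/7}.
\end{align*}
They are obtained by inserting the optimizers \cite{Na}, which are normalized dilates of $\cosh^{-2}$ and $\cosh^{-4}$, respectively. The first identity gives (ii), and also (i) for $d=1$.

Let $d=3$, $\|\psi\|=1$ and $T=(\psi,h\psi)$. Write $\psi=\psi_0+\psi_1$, where $\psi_0$ is the component in the lowest Landau level ($\psi_0=0$ if $B=0$). The function $u(x_3)=\|\psi_0(\cdot,x_3)\|_{L^2(\R^2)}$ satisfies $\|u\|\leq1$ and $\|u'\|^2\leq T$. By \cite{Ca}, every $f$ in the lowest Landau level of the plane satisfies
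$$
\int_{\R^2}|f|^q\,dx\leq\frac2q\Big(\frac B{2\pi}\Big)^{q/2-1}\|f\|^q\qquad(q\geq2)\,,
$$
with equality for $\phi_0$. Thus
\begin{equation}\label{eq:lll}
\int|\psi_0|^{5/2}dx\leq\frac45\Big(\frac B{2\pi}\Big)^{1/4}\int u^{5/2}\,dx_3\leq B^{1/4}T^{1/8}\,.
\end{equation}
Next, $2B\|\psi_1\|^2\leq T$ and $\|\Pi\psi_1\|^2\leq3T/2$. The diamagnetic and Gagliardo--Nirenberg inequalities give
\begin{equation}\label{eq:hll}
\int|\psi_1|^{5/2}dx\leq C\|\psi_1\|^{7/4}T^{3/8}\,.
\end{equation}
Hence $N^{1/4}\int|\psi|^{5/2}dx\leq C(\epsilon^{7/8}T^{1/8}+\epsilon^{5/8}T^{3/8})$. It follows that $\cE(2)\geq-C\epsilon$, and that almost minimizers have $T\leq C\epsilon$.

For $0<c<1$, the normalized Gaussian proportional to $\exp(-(B+c\epsilon)|x_\perp|^2/4-c\epsilon x_3^2)$ has energy at most $(2c-c^{3/8}/C)\epsilon$, which is negative for small $c$. Since $\cE$ is concave, (i) follows.

In the situation of (iii) we have $\epsilon/B\to0$, so $\|\psi_1\|\to0$ for almost minimizers. By \eqref{eq:hll}, $\psi_1$ changes the nonlinear term by $o(\epsilon)$. Now \eqref{eq:lll} and the second identity with $\lambda=\frac45J(NB/2\pi)^{1/4}$ give (iii).

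Finally, $\ED(1,\cdot)$ is upper semicontinuous, being an infimum over $C_c^\infty$. Continuity at zero follows from $\ED(1,B)\geq\ED(1,0)-B$. For $B>0$, replace $\psi$ by $\lambda\psi(\lambda x_\perp,x_3)$ and $B$ by $\lambda^2B$. This multiplies the transverse energy by $\lambda^2$ and the nonlinear term by $\lambda^{1/2}$. Both are locally bounded for almost minimizers by \eqref{eq:lll} and \eqref{eq:hll}, and continuity follows.
\end{proof}

\subsection{An uncertainty principle}

The next lemma says that charge fluctuations can only be suppressed by exciting particles. It is an operator version of the idea of \cite{PiSt}.

\begin{lemma}\label{uncert}
Let $\cC\subset\R^d$ be a cube and let $f:\cC\to\mathbb C$ satisfy $|f|^2\leq2$. For $1\leq i\leq n$ let $q_i$ be unit vectors in a real Euclidean space, and let $P_i$ be an orthogonal projection in $L^2(\cC)$, acting in the variable $x_i$. Let $\mu,R>0$, and let $\beta\in(0,1)$ solve $\mu\beta^2+\beta=1$. Then, with $f_i=f(x_i)$, one has in $L^2(\cC^n)$
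$$
\Big|\sum_iq_if_i\Big|^2\geq\beta\sum_i|f_i|^2-\Big(1+\frac n\mu\Big)\sum_if_iP_i\bar f_i-4\sum_i\Big(\frac1R+R(1-P_i)\Big)\,.
$$
\end{lemma}

\begin{proof}
Consider the vector-valued operators
$$
F=\sum q_if_i\,,\quad F^\dagger=\sum q_i\bar f_i\,,\quad D=\sum q_if_iP_i\,,\quad D^\dagger=\sum q_iP_i\bar f_i\,.
$$
Let $\Psi$ be normalized, write $\langle\cdot\rangle$ for expectations in $\Psi$, and put $T=\sum\langle f_iP_i\bar f_i\rangle$. Operators belonging to different particles commute, so $\|F^\dagger\Psi\|=\|F\Psi\|$ and
\begin{align*}
\re(F\Psi,D\Psi)-\re(F^\dagger\Psi,D^\dagger\Psi)&=\sum\re\langle|f_i|^2P_i\rangle-T\,,\\
\|D\Psi\|^2-\|D^\dagger\Psi\|^2&=\sum\langle P_i|f_i|^2P_i\rangle-T\,.
\end{align*}
The Schwarz inequality gives $\|D^\dagger\Psi\|^2\leq nT$. For $\lambda>0$ we expand
$$
\|(F-\beta D)\Psi\|^2+\lambda^{-1}\|(\lambda F^\dagger+\beta D^\dagger)\Psi\|^2\geq0
$$
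and insert these relations. Replacing $P_i$ by $1$ in the two sums above costs at most $8\sum\|(1-P_i)\Psi\|$ in total, and we obtain
\begin{align*}
(1+\lambda)\|F\Psi\|^2\geq{}&(2\beta-\beta^2)\Big(\sum\langle|f_i|^2\rangle-T\Big)\\
&-\beta^2(1+\lambda^{-1})nT-8\sum\|(1-P_i)\Psi\|\,.
\end{align*}
We take $\lambda=\mu\beta^2$, so that $1+\lambda=2-\beta$, and divide by $1+\lambda$. Since $2x\leq R^{-1}+Rx^2$, the assertion follows.
\end{proof}

\subsection{Localization of the interaction}

For the rest of this section we fix a sequence $(N,B)$ as in Theorem \ref{sharp}. In both cases $(B_d+\epsilon)/k^2$ is bounded by a negative power of $N$, and $k^2\leq N\epsilon$. We can therefore choose $R$ to be a small positive power of $N$ such that
\begin{equation}\label{eq:R}
R^4(B_d+\epsilon)/k^2\to0\,.
\end{equation}
We put $\ell=R/k$ and $\Lambda=k^2/R$.

We use two small parameters $\alpha$ and $\delta$. From now until the end of the section, $o(1)$ denotes a quantity which vanishes when first $N\to\infty$, then $\alpha\to0$, and then $\delta\to0$. Constants, other than those in Proposition \ref{scales} and Lemma \ref{func}, may depend on $\alpha$ and $\delta$, and $N$ is assumed to be large. Fix a real, even $\chi\in C_c^\infty((-\frac12,\frac12)^d)$ with $\int\chi^2=1$ and $\chi^2\leq1+\alpha$.

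\begin{lemma}\label{local}
There are a number $0\leq\tau=o(1)$ and even functions $u$ on $\R^d$ and $K$ on $\R^2$ such that
$$
H_N\geq(1-\tau)\sum_ih_i+V[w^\sharp]-o(N\epsilon)\,,\qquad w^\sharp=K(x_\perp)\,u\cdot(\chi*\chi)(\cdot/\ell)\,.
$$
The function $K$ is real and positive definite, $K(0)=1$, and $K\equiv1$ if $d=3$. The function $\hat u$ is supported in $\{\alpha k\leq|p|\leq k/\alpha\}$, and $0\leq\hat u\leq v_d$.
\end{lemma}

In particular, $\hat u\leq C\epsilon k^{-d}$ and $u(0)\leq C\epsilon$.

\begin{proof}
We keep only the scales in the set
$$
\cS=\begin{cases}\{\delta<kr<1/\delta\}&\text{if }d=3,\\ \{B^{-1/2}<r<\delta/k,\ \delta<kt<1/\delta\}&\text{if }d=1.\end{cases}
$$
Let $w=\int_\cS w_{r,t}\,dm$ and $\tau=\int_{\cS^c}\omega_{r,t}\,dm$. For $d=3$ we have $b=g=1$, so $\tau$ depends only on $\delta$ and tends to zero with it. For $d=1$, \eqref{eq:weight} gives $\tau\leq C_0\delta^{1/10}+C_0g^{-1}(1+\ln(1/\delta))$ with an absolute constant $C_0$, and $g\to\infty$. Thus $\tau=o(1)$, and Proposition \ref{scales} implies
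$$
H_N\geq(1-\tau)\sum_ih_i+V[w]-o(N\epsilon)\,.
$$

Define $v$ on $\R^d$ by $\hat v(p)=gk^{1-d}Y(p/k)$, where
$$
Y(p)=\int_\delta^{1/\delta}|\hat\varphi_1(\sigma p)|^2\sigma\,d\sigma\quad(d=3),\qquad
Y(p)=\int_\delta^{1/\delta}|\hat\varphi_2(\sigma p)|^2\,\frac{d\sigma}\sigma\quad(d=1).
$$
Then $\hat v\leq v_d$, and $Y$ is a Schwartz function. By analyticity, $Y(p)>0$ for $p\neq0$. For $d=3$ we have $w=v$. For $d=1$,
$$
\hat w(\xi)=\frac{Y(\xi_3/k)}{|\xi|^2}\int_{|\xi|/\sqrt B}^{\delta|\xi|/k}|\hat\varphi_1(\sigma)|^2\sigma\,d\sigma\,.
$$
Since $(2\pi)^{-2}\int r^2|\hat\varphi_1(r\xi)|^2d\xi_\perp\leq2$ and $\ln b\leq g$, we have $w(0)\leq v(0)$. Still for $d=1$, let
$$
\hat K(\xi_\perp)=\frac{4\pi}{\ln(b/L^4)\,|\xi_\perp|^2}\,\one(Lk<|\xi_\perp|<\sqrt B/L)\,,
$$
so that $K(0)=1$. Because $g^{-1}\ln b\to1$, we can fix $L=L(\alpha,\delta)$ so large that
$$
\hat w(\xi)\geq(1-\alpha)\hat K(\xi_\perp)\hat v(\xi_3)\qquad\text{for }|\xi_3|\leq2k/\alpha\,.
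$$

In both dimensions we put $\hat u=(1-\alpha)^2\,\hat v\,\one(\alpha k\leq|p|\leq k/\alpha)$. The Fourier transform of $u\cdot(\chi*\chi)(\cdot/\ell)$ is the convolution of $\hat u$ with a rapidly decaying probability density of width $k/R$. On $\{\alpha k/2\leq|p|\leq2k/\alpha\}$ it is therefore at most $(1-\alpha)\hat v$. Its integral over the complement of this set is $O(\epsilon R^{-m})$ for every $m$. Thus $w-w^\sharp$ is positive definite up to a function of supremum norm $O(\epsilon R^{-m})$, and
$$
V[w]\geq V[w^\sharp]-\tfrac N2(v(0)-u(0))-O(N^2\epsilon R^{-m})\,.
$$
The ratio $(v(0)-u(0))/\epsilon$ does not depend on $N$ and tends to zero with $\alpha$. Taking $m$ large completes the proof.
\end{proof}

\subsection{The kinetic energy of the excitations}

For $y\in\R^d$ let $\cC_y$ be the cube of side $\ell$ centered at $y$, and let $\chi_y=\chi((\cdot-y)/\ell)$. Put $A_y=A(y)$ if $d=3$ and $A_y=0$ if $d=1$. We define the unit vectors
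$$
\Omega_y(x)=\ell^{-d/2}e^{-ieA_y\cdot x}\one_{\cC_y}(x)\,,\qquad c_{y,p}(x)=\chi_y(x)e^{ip\cdot x}\Omega_y(x)\,.
$$
They satisfy $(2\pi)^{-d}\iint|c_{y,p}\rangle\langle c_{y,p}|\,dp\,dy=1$. Let
$$
\cT=\iint_{|p|\geq\alpha k}p^2\,|c_{y,p}\rangle\langle c_{y,p}|\,\frac{dp\,dy}{(2\pi)^d}\,.
$$

\begin{lemma}\label{kin}
One has $\cT\leq(1+\alpha/2)\,h^{(d)}\one(h^{(d)}>\Lambda)+o(\epsilon)$.
\end{lemma}

\begin{proof}
Let $\Pi_y=-i\nabla+eA_y$. By \eqref{eq:R}, $B_d\ell^2\leq1$. Hence $\Pi-\Pi_y$ is an affine function which is $O(\ell^{-1})$ on $\cC_y$ and has gradient $O(\ell^{-2})$. Plancherel's theorem gives
$$
\|\cT^{1/2}\psi\|\leq\Big(\int\|\Pi_y(\chi_y\psi)\|^2\,\frac{dy}{\ell^d}\Big)^{1/2}\leq\|\Pi\psi\|+C\ell^{-1}\|\psi\|\,.
$$
Since $(B_d+\ell^{-2})/\Lambda\to0$, we get $(\psi,\cT\psi)\leq(1+\alpha/4)(\psi,h^{(d)}\psi)$ for $\psi$ in the range of $\one(h^{(d)}>\Lambda)$.

Now let $\psi$ be in the range of $\one(h^{(d)}\leq\Lambda)$. Each component of $\Pi$ changes the Landau index by at most one. It therefore maps the range of $\one(h^{(d)}\leq\lambda)$ into that of $\one(h^{(d)}\leq\lambda+2B_d)$, with norm at most $(\lambda+B_d)^{1/2}$. Consequently, any product of $j$ components of $\Pi$, applied to $\psi$, has norm at most $C_j\Lambda^{j/2}\|\psi\|$. Using the Leibniz rule and $\ell^{-2}\leq\Lambda$, we find for every integer $m\geq1$
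$$
(\psi,\cT\psi)\leq(\alpha k)^{2-2m}\int\big\||\Pi_y|^m(\chi_y\psi)\big\|^2\,\frac{dy}{\ell^d}\leq C_mk^2R^{-m}\|\psi\|^2\,.
$$
A general $\psi$ is the sum of two such functions. The assertion follows from the triangle inequality for $\cT^{1/2}$ by taking $m$ large.
\end{proof}

\subsection{A mean-field bound}

Let $n_y$ now denote the number of particles in $\cC_y$. (For $d=1$ this refers to their third coordinates.) We put $\rho_y=n_y/\ell^d$ and $\tilde h=\min\{h^{(d)},\alpha\Lambda/2\}$.

\begin{lemma}\label{mf}
Let $1\leq a\leq2$, let $C_3>0$ be independent of $N$, and put $a'=a(1+\alpha)^2/(1-\alpha)$. Then
$$
\sum_i\tilde h_i-\int_{\R^d}\min\{a\cF(\rho_y),C_3\epsilon\rho_y\}\,dy\geq\frac N{1-\alpha}\,\cE(a')-o(N\epsilon)\,.
$$
\end{lemma}

\begin{proof}
Define the convex function $\Theta$ by $\Theta(0)=0$ and $\Theta'=\min\{a\cF',2C_3\epsilon\}$. Since $\cF$ is a power with exponent between $1$ and $2$, we have $\Theta(\rho)\geq\min\{a\cF(\rho),C_3\epsilon\rho\}$, and $\Theta'$ is concave and subadditive. If $\cF_a^*$ denotes the Legendre transform of $a\cF$, then
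\begin{equation}\label{eq:legendre}
\Theta(\sigma)=\sigma\Theta'(\sigma)-\cF_a^*(\Theta'(\sigma))\qquad\text{for all }\sigma\geq0\,.
\end{equation}

In the spirit of \cite{Le}, we let some of the particles generate a potential for the others. Let $S$ be a random subset of $\{1,\dots,N\}$ which contains each index independently with probability $\alpha$, and let $\mathbb E$ denote the average over $S$. Put
$$
\sigma_y=\frac{\#\{j\in S:x_j\in\cC_y\}}{\alpha\ell^d}\,,\quad
\sigma'_y=\frac{\#\{j\notin S:x_j\in\cC_y\}}{(1-\alpha)\ell^d}\,,\quad U_y=\Theta'(\sigma_y)\,.
$$
By Jensen's inequality, $\Theta(\rho_y)\leq\mathbb E\,\Theta(\sigma_y)$. If $n_y\geq1$ and $X$ is binomially distributed with parameters $n_y-1$ and $\alpha$, then
$$
\mathbb E\,(\sigma_y-\sigma_y')U_y=\rho_y\,\mathbb E\Big[\Theta'\Big(\frac{X+1}{\alpha\ell^d}\Big)-\Theta'\Big(\frac X{\alpha\ell^d}\Big)\Big]\leq\rho_y\,\Theta'\Big(\frac1{\alpha\ell^d}\Big)\,.
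$$
The last factor is at most $Ck^{3/4}$ if $d=3$ and $Cg^{3/2}k^{1/2}$ if $d=1$, so it is $o(\epsilon)$.

Let $U(x)=\ell^{-d}\int_{\cC_x}U_y\,dy$. Using \eqref{eq:legendre}, $\int\rho_y\,dy=N$ and the convexity of $\cF_a^*$, we bound the operator in the lemma from below by
\begin{equation}\label{eq:linear}
\mathbb E\Big[\frac1{1-\alpha}\sum_{i\notin S}\big(\tilde h_i-U(x_i)\big)+\int\cF_a^*(U)\,dx\Big]-o(N\epsilon)\,.
\end{equation}
For fixed $S$, the function $U$ depends only on the positions $x_j$ with $j\in S$, and these are parameters in the operator in brackets. With $P=\one(h^{(d)}\leq\alpha\Lambda/2)$ we have
$$
U\leq(1+\alpha)PUP+(1+\alpha^{-1})\,2C_3\epsilon\,(1-P)\,.
$$
Since $\Lambda/\epsilon\to\infty$, it follows that $\tilde h-U\geq\inf\spec(h^{(d)}-(1+\alpha)U)$, and this number is non-positive. With $N'=N/(1-\alpha)$, the operator in brackets in \eqref{eq:linear} is thus at least
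\begin{align*}
&\inf_{\|\psi\|=1}\Big(N'(\psi,h^{(d)}\psi)-\int\big((1+\alpha)N'|\psi|^2U-\cF_a^*(U)\big)\,dx\Big)\\
&\qquad\geq\inf_{\|\psi\|=1}\Big(N'(\psi,h^{(d)}\psi)-a\int\cF\big((1+\alpha)N'|\psi|^2\big)\,dx\Big)\geq N'\cE(a')\,.\qedhere
\end{align*}
\end{proof}

\subsection{Conclusion of the proof}

We start from Lemma \ref{local}. Fix the charges and, if $d=1$, also the transverse coordinates. Since $K$ is positive definite, there are real unit vectors $q_i$ with $q_i\cdot q_j=e_ie_jK(x_{i,\perp}-x_{j,\perp})$. Then
$$
V[w^\sharp]=\frac12\iint\hat u(p)\Big(\Big|\sum_iq_i\chi_y(x_i)e^{ip\cdot x_i}\Big|^2-\sum_i\chi_y(x_i)^2\Big)\frac{dp\,dy}{(2\pi\ell)^d}\,.
$$
Put $\theta=1-\tau-2\alpha$. For fixed $y$ and $p$ with $\hat u(p)>0$, we split the configuration space according to which particles lie in $\cC_y$. On each part with $n_y\geq1$ we apply Lemma \ref{uncert} to these particles, with
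$$
f=\chi_ye^{ip\cdot x}\,,\qquad P_i=|\Omega_y\rangle\langle\Omega_y|_i\,,\qquad \mu=\frac{\rho_y\hat u(p)}{2\theta p^2}\,.
$$
We consider the three resulting terms in turn.

First, $\frac12\rho_y\hat u\,(1-\beta)=G(\theta p^2,\rho_y\hat u)$ and $\sum_i\chi_y(x_i)^2\leq(1+\alpha)n_y$. The properties of $G$ give
$$
\int G(\theta p^2,\rho_y\hat u(p))\,\frac{dp}{(2\pi)^d}\leq\min\big\{\theta^{-1}\cF(\rho_y),\ \tfrac12u(0)\rho_y\big\}\,.
$$

Second, $f_iP_i\bar f_i=|c_{y,p}\rangle\langle c_{y,p}|_i$. Its coefficient is $\theta p^2+\hat u/(2\ell^d)$, which is the same on all parts of the configuration space. The total contribution of these terms is at most $\theta\sum_i\cT_i+CN\epsilon R^{-d}$.

Third, Poincar\'e's inequality in $\cC_y$, applied to $e^{ieA_y\cdot x}\psi$, together with $B_d\ell^2\leq1$, gives
$$
\int\big(\one_{\cC_y}-|\Omega_y\rangle\langle\Omega_y|\big)\frac{dy}{\ell^d}\leq C\ell^2(h^{(d)}+B_d)\,.
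$$
By \eqref{eq:R}, the last term in Lemma \ref{uncert} therefore contributes at most
$$
C\epsilon\sum_i\big(R^{-1}+R\ell^2(h_i^{(d)}+B_d)\big)\leq\alpha\sum_ih_i^{(d)}+o(N\epsilon)\,.
$$

The kinetic energy left for each particle is $(\theta+\alpha)h^{(d)}-\theta\cT$. By Lemma \ref{kin} this is at least $\theta\tilde h-o(\epsilon)$. With $a=(1+\alpha)/\theta^2=1+o(1)$ we have shown that
$$
H_N\geq\theta\Big(\sum_i\tilde h_i-\int\min\{a\cF(\rho_y),C_3\epsilon\rho_y\}\,dy\Big)-o(N\epsilon)\,.
$$
Lemmas \ref{mf} and \ref{func}(i) now give $H_N\geq(1+o(1))N\cE(1)$. For $d=3$ this is the lower bound in part (a). For $d=1$ it is the lower bound in part (b), by Lemma \ref{func}(ii).
\qed

\section{Proof of the upper bounds}\label{sec:upper}

\subsection{Trial states}

We use the construction of \cite{So} in the bosonic Fock space, with complex conjugate orbitals for the two charges. In the following lemma $h$ refers to $e=+1$.

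\begin{lemma}\label{trial}
Let $\phi,\zeta_1,\dots,\zeta_M$ be in the form domain of $h$. Assume that the $\zeta_j$ are orthonormal and that all products $\bar\zeta_j\zeta_l$ are real. Put
$$
t_j=(\zeta_j,h\zeta_j)\,,\qquad \varrho_j=\re(\bar\phi\zeta_j)\,,\qquad D_j=\iint\frac{\varrho_j(x)\varrho_j(x')}{|x-x'|}\,dx\,dx'\,.
$$
For any $\gamma_j\geq0$ there is a normalized vector in Fock space with energy
$$
(\phi,h\phi)+\sum_j\Big(t_j\gamma_j+D_j\big(\gamma_j-\sqrt{\gamma_j(\gamma_j+1)}\,\big)\Big)\,.
$$
Its particle number has mean $\bar n=\|\phi\|^2+\sum\gamma_j$ and variance at most $C(1+\max\gamma_j)\bar n$.
\end{lemma}

\begin{proof}
Let $b_j$ be the annihilation operator of $(\zeta_j,-\bar\zeta_j)/\sqrt2$, where the two entries correspond to $e=\pm1$. Take the product of squeezed states with $\langle b_j^*b_j\rangle=\gamma_j$ and $\langle b_j^2\rangle=-\sqrt{\gamma_j(\gamma_j+1)}$, with all other modes empty. Apply to it the Weyl operator which shifts the field by $(\phi,\bar\phi)/\sqrt2$. In normal-ordered expectations the two field operators are then replaced by
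$$
2^{-1/2}\Big(\phi+\sum\zeta_jb_j\Big)\qquad\text{and}\qquad 2^{-1/2}\Big(\bar\phi-\sum\bar\zeta_jb_j\Big)\,.
$$
In the charge density the constant terms cancel. So do the quadratic ones, because $\bar\zeta_j\zeta_l$ is real. What remains is $\sum\varrho_j(b_j+b_j^*)$, and this gives the formula for the energy. The number operator becomes $\|\phi\|^2+\sum b_j^*b_j$ plus a linear term, so the remaining assertions follow from Wick's rule.
\end{proof}

The minimum of $t\gamma+D(\gamma-\sqrt{\gamma(\gamma+1)})$ over $\gamma\geq0$ equals $-G(t,D)$, and the minimizing $\gamma$ stays bounded when $D/t$ does.

\subsection{Proof of Theorems \ref{order} and \ref{sharp}}

Consider a sequence $(N,B)$ with $N\to\infty$. For Theorem \ref{order} it suffices to find a subsequence along which $\limsup E(N,B)/(N\epsilon)<0$. For Theorem \ref{sharp} we may pass to subsequences as well. We can thus assume that one of the following holds:
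\begin{enumerate}
\item[(I)] $B/N^{2/5}$ has a finite limit $B_*$;
\item[(II)] $B/N^{2/5}\to\infty$ and $B/N^{4/3}\to0$;
\item[(III)] $B/N^{4/3}$ has a limit in $(0,\infty]$.
\end{enumerate}
We put $d=3$ in cases (I) and (II), and $d=1$ in case (III). Fix a smooth, compactly supported function $\Phi$ with $0<\|\Phi\|<1$. In case (I) it is a function on $\R^3$, and we put $\phi(x)=N^{4/5}\Phi(N^{1/5}x)$. In the other two cases it is a real function on $\R$, and we put
$$
\phi(x)=\phi_0(x_\perp)\phi_1(x_3)\,,\qquad \phi_1(x_3)=N^{1/2}\epsilon^{1/4}\Phi(\epsilon^{1/2}x_3)\,.
$$
Let $\phi^{(d)}=\phi$ and $\rho_*=k^4$ if $d=3$, and let $\phi^{(d)}=\phi_1$ and $\rho_*=k^2/g$ if $d=1$. Up to a factor with a positive limit, $\rho_*^{-1/2}\phi^{(d)}$ is a dilate of a fixed smooth function, with length scales at least $c(B_d+\epsilon)^{-1/2}$.

Choose $\ell$ with $k\ell\to\infty$ and $\ell^2(B_d+\epsilon)\to0$, and fix $\delta>0$. We tile $\R^d$ by cubes of side $\ell$ and keep those whose center $y$ satisfies $|\phi^{(d)}(y)|^2\geq\delta\rho_*$. Uniformly on these cubes, $\phi^{(d)}/\phi^{(d)}(y)\to1$. If $d=3$, then also $|A|=O((B+\epsilon)^{1/2})=o(k)$ on them.

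In each such cube we take the real, normalized Dirichlet eigenfunctions $u$ with eigenvalue $p^2$, where $\delta k<|p|<k/\delta$. With $\vartheta=\phi^{(d)}(y)/|\phi^{(d)}(y)|$, we put $\zeta=\vartheta u$ if $d=3$ and $\zeta=\vartheta\phi_0u$ if $d=1$. These functions satisfy the assumptions of Lemma \ref{trial}. Their number is $O(k^dN/\rho_*)=o(N)$, and $t\leq(1+o(1))p^2$.

To estimate $D$ we use that $(f,(-\Delta+\sigma)^{-1}f)\geq(f,u)^2/(p^2+\sigma)$ for real $f$ and $\sigma\geq0$. For $d=1$ we first take the Fourier transform in $x_\perp$ and put $\sigma=|\xi_\perp|^2$. The result is $D\geq(1-o(1))|\phi^{(d)}(y)|^2\,\upsilon(p)$, where
$$
\upsilon(p)=\frac{4\pi}{p^2}\quad(d=3)\,,\qquad \upsilon(p)=\int_0^\infty\frac{e^{-\sigma/B}}{\sigma+p^2}\,d\sigma\quad(d=1)\,.
$$
We choose each $\gamma$ optimally for $t=p^2$ and $D=|\phi^{(d)}(y)|^2\upsilon(p)$. These numbers $\gamma$ are bounded uniformly in $N$. The sum over $y$ and $p$ is a Riemann sum, and so the trial energy is at most
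\begin{equation}\label{eq:upper}
(\phi,h\phi)-\iint G\big(p^2,|\phi^{(d)}(x)|^2\upsilon(p)\big)\,\frac{dp\,dx}{(2\pi)^d}+o(N\epsilon)\,.
\end{equation}
The integral extends over $\delta k<|p|<k/\delta$ and $|\phi^{(d)}(x)|^2\geq\delta\rho_*$.

We claim that \eqref{eq:upper} is also an upper bound on $E(N,B)$. Adding a distant particle shows that $E(N,B)\leq E(n,B)\leq0$ for $n\leq N$. For $n>N$ we have $\epsilon(n,B)\leq(n/N)\epsilon(N,B)$, so Section \ref{sec:order} gives $E(n,B)\geq-C(n/N)^2N\epsilon$. If $\mathsf p_n$ is the probability of finding $n$ particles in the trial state, the trial energy is therefore at least
$$
E(N,B)-CN\epsilon\sum_{n>N}(n/N)^2\,\mathsf p_n\,.
$$
The particle number has mean $(\|\Phi\|^2+o(1))N$ and variance $O(N)$. Since $\|\Phi\|<1$, the sum is $O(1/N)$, which proves the claim.

If $B/N^{4/3}\to\infty$, then $\upsilon(p)=(1+o(1))g$ on the range of integration. In this case, and in cases (I) and (II), we let $\delta\to0$ and obtain
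$$
E(N,B)\leq(\phi,h\phi)-\int_{\R^d}\cF(|\phi^{(d)}|^2)\,dx+o(N\epsilon)\,.
$$
We now optimize over $\Phi$, using the continuity of $\ED(1,\cdot)$ at $B_*$ in case (I), and parts (iii) and (ii) of Lemma \ref{func} in the other cases. This yields $E(N,B)\leq(1+o(1))N\cE(1)$. Theorem \ref{sharp} follows, and so does Theorem \ref{order} for these sequences.

It remains to treat case (III) with a finite limit. Then $g$ is bounded and $B$ is comparable to $k^2$, so $\upsilon(p)\geq c>0$ for $|p|\leq k$. We replace $\Phi$ by $\lambda^{1/2}\Phi(\lambda\,\cdot)$ with a small $\lambda>0$. The first term in \eqref{eq:upper} is at most $C\lambda^2N\epsilon$. The density $|\phi_1|^2$ is of order $\lambda k^2$ on an interval of length of order $\lambda^{-1}\epsilon^{-1/2}$. For $\delta$ small depending on $\lambda$, the momenta of order $\lambda^{1/2}k$ then contribute at least
$$
c\,\lambda^{1/2}k^3\epsilon^{-1/2}\geq c'\lambda^{1/2}N\epsilon
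$$
to the integral. Choosing $\lambda$ small enough gives $\limsup E(N,B)/(N\epsilon)<0$, and Theorem \ref{order} is proved.
\qed

\end{document}
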